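\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cH}{\mathcal H}
\newcommand{\hH}{\widehat{\mathcal H}}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\hE}{\widehat E_2}
\newcommand{\cG}{\mathcal G}
\newcommand{\bs}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dv}{div}

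\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}

\title{Class Numbers of Reductive Groups and Mock Modular Forms of Higher Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Hurwitz class numbers count elliptic integral conjugacy classes in the Lie algebra of $\mathrm{SL}_2$, and by a theorem of Zagier their generating series is mock modular of weight $3/2$. We prove the corresponding theorem for every reductive group $G$ over $\IQ$ with a compact maximal torus over $\IR$, and for every arithmetic subgroup. Counting each elliptic class with the Euler characteristic of its centralizer gives a mock modular form of weight $\frac12\dim G$ whose depth, measured over quasimodular forms, is at most the rational rank of $G$. For split groups this depth equals the rank. The completion is an explicit sum over parabolic subgroups, in which those of rank $r$ contribute the complementary $r$-tuple error function of their fundamental coweights. In particular $\mathrm{Sp}_{2g}(\IZ)$ gives a form of depth $g$ that counts abelian varieties with extra endomorphisms, and $E_8(\IZ)$ gives a form of level one and depth eight.
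\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Mock modular forms have two classical sources. One is Ramanujan's mock theta functions, which Zwegers \cite{Zw} explained through theta series of Lorentzian lattices. The other is Zagier's theorem \cite{Za} that the generating series $\sum H(n)q^n$ of Hurwitz class numbers has a modular completion of weight $3/2$. The first source has been extended to all signatures by Alexandrov, Banerjee, Manschot and Pioline \cite{ABMP} and by Nazaroglu \cite{Na}, with a geometric treatment by Funke and Kudla \cite{FK}. Their generalized error functions led to the notion of mock modular forms of higher depth, which now governs Vafa--Witten and related invariants \cite{Ma,AMP}.

Much less is known about the second source. As Bringmann and Nazaroglu point out in \cite{BN}, indefinite theta series and their variants have remained almost the only way to reach higher depth. They give another one in depth two, by coupling two Eisenstein series of Zagier's type. This leaves the arithmetic question: what do class numbers become in depth $r$?

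In this paper we answer it for all $r$. A binary quadratic form is an element of the Lie algebra of $\mathrm{SL}_2$, and $H(n)$ is a sum of orbifold Euler characteristics of stabilizers. This description includes the value $H(0)=-1/12=\chi(\mathrm{SL}_2(\IZ))$. For an arithmetic group $\Gamma\subset G(\IQ)$ and a $\Gamma$-stable lattice $\Lambda$ in the Lie algebra we therefore consider
\begin{equation}\label{eq:intro}
\sum_{X\in\Gamma\bs\Lambda,\ X\text{ elliptic}}\chi(\Gamma_X)\,q^{Q(X)},
\end{equation}
where $Q$ is a negative multiple of the trace form. For compact $G$ this is the theta series of a definite lattice. We show that, whenever $G(\IR)$ has a compact maximal torus, it is a mock modular form of weight $\frac12\dim G$. We also find its shadow, its completion and, for split groups, its exact depth (Theorem \ref{thm:main}). The shadow is built from the same series for Levi subgroups, and the completion from the $r$-tuple error functions of \cite{Na}. For $\mathrm{Sp}_4$ the theorem yields an exact formula for the coefficients of \eqref{eq:intro} in terms of Hurwitz class numbers (Corollary \ref{cor:Sp4}).

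The proof integrates the Kudla--Millson theta form \cite{KM} of the adjoint representation over the locally symmetric space of $G$. For $\mathrm{SL}_2$ this is Funke's proof of Zagier's theorem \cite{Fu}; see also \cite{BF}. The boundary behaviour of Kudla--Millson forms on orthogonal groups was studied by Funke and Millson \cite{FM}, and mock modular forms of depth one arise from the boundary in \cite{EGT,Ga}. Our kernel has vanishing constant terms, so it is very cuspidal in the sense of Laumon \cite{La}. The sum over parabolic subgroups and the truncation we use are modelled on the trace formula \cite{Ar,Ch}, although we use no result from that theory. The idea of letting the Weil representation act on such a formula appears in W.~Zhang's work \cite{Zh}, and Kudla--Millson forms serve as test functions in \cite{MSY}. What we add is an exact computation of the boundary terms for an arbitrary group, and a proof that non-semisimple classes do not contribute to the holomorphic part.

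Section \ref{sec:prelim} fixes notation and lists the results we quote. Section \ref{sec:kernels} contains the computations over $\IR$. In Section \ref{sec:main} we state and prove the main theorem and give examples, and Section \ref{sec:discussion} lists some open questions. A lemma in reduction theory is proved in Appendix \ref{app}.

\section{Arithmetic Groups and Mock Modular Forms}\label{sec:prelim}
Throughout, $q=e^{2\pi i\tau}$, $v=\operatorname{Im}\tau>0$, $t=1/(8\pi v)$, and $L=-2iv^2\partial_{\bar\tau}$ is the lowering operator.

Let $G\subset\mathrm{GL}(V)$ be a connected reductive group over $\IQ$ without nontrivial rational characters, and let $\fg$ be its Lie algebra. We write $gX$ for the adjoint action. Fix a rational $\nu>0$ and put $B(X,X')=-\nu\tr(XX')$ and $Q(X)=\frac12B(X,X)$. Choose a Euclidean structure on $V_\IR$ for which $G(\IR)$ is stable under adjoints. Then $\fg_\IR=\fk\oplus\fs$ splits into skew and symmetric elements, and we write
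\[
X=x+y,\qquad \ip X{X'}=\nu\tr(XX'^*),\qquad 2Q(X)=|x|^2-|y|^2,\qquad b=\dim\fs .
\]
The Laplacian of $B$ is $\Delta=\Delta_x-\Delta_y$. Let $D=G(\IR)/K$ be the symmetric space, with base point $z_0$ and metric $\ip{\,}{\,}$ on $\fs$. For $z=gz_0$ put $|X|_z=|g^{-1}X|$. We call $X$ \emph{elliptic} if it is semisimple with purely imaginary eigenvalues, and we say $G$ is of \emph{equal rank} if $\fk$ contains a Cartan subalgebra of $\fg_\IR$.

Let $\Gamma\subset G(\IQ)$ be arithmetic. A \emph{test function} is a $\Gamma$-invariant function $\varphi$ on $\fg(\IQ)$ that is supported on a lattice and periodic under a lattice. For a $G$-invariant polynomial $p$ on $\fg$ we define the \emph{class number series}
\begin{equation}\label{eq:defH}
\cH_G[\varphi,p](\tau)=\sum_{X\in\Gamma\bs\fg(\IQ),\ X\text{ elliptic}}\chi(\Gamma_X)\,\varphi(X)\,p(X)\,q^{Q(X)}
\end{equation}
if $G$ is of equal rank, and we set $\cH_G=0$ otherwise. Here $\chi(\Gamma_X)$ is the orbifold Euler characteristic of the centralizer; it equals $1/|\Gamma_X|$ for regular $X$. Passing to a subgroup of finite index multiplies \eqref{eq:defH} by the index. So \emph{we assume that $\Gamma$ is neat}, except in the examples, where we divide by the index.

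Let $P$ be a rational parabolic subgroup with unipotent radical $N$. Let $M_P\subset P/N$ be the common kernel of the rational characters. Then $\fl_P=\fp/\fn=\fm_P\oplus\fa_P$ is an orthogonal sum, with $\fa_P$ the Lie algebra of the rationally split centre. Identifying $P/N$ with a rational Levi subgroup, we see that $M_P$ and the image $\Gamma_M$ of $\Gamma\cap P$ satisfy the same assumptions as $G$ and $\Gamma$. Over $\IR$ we identify $\fl_P$ with $\fp\cap\fp^*$. On $\fp$, the polynomials $p$ and
\[
d_P(X)=\det(\ad X|_\fn)
\]
factor through $\fl_P$. The constant term of $\varphi$ is the function on $\fl_P(\IQ)$ given by
\[
\varphi_P(X)=\frac{\vol((\Gamma\cap N)\bs N(\IR))}{\vol(\fn_\IR/\Lambda_\fn)}\sum_{U\in\fn(\IQ)/\Lambda_\fn}\varphi(X+U),
\]
where $\Lambda_\fn\subset\fn(\IQ)$ is any lattice of periods and the measures correspond under $\exp$. This construction is transitive for nested parabolic subgroups. For $H\in\fa_P(\IQ)$ the function $\varphi_{P,H}=\varphi_P(\,\cdot+H)$ is a test function for $M_P$.

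If $P$ is maximal, $H_P$ denotes the unit vector in $\fa_P$ that has positive eigenvalues on $\fn$. We then write $\varphi_{P,h}$ for $\varphi_{P,hH_P}$ and define invariant polynomials $p_{P,0}$, $p_{P,1}$ on $\fm_P$ by
\begin{equation}\label{eq:pP}
(p\,d_P)(Z+hH_P)=p_{P,0}(Z)+h\,p_{P,1}(Z)+O(h^2).
\end{equation}

For a polynomial $F$ on $\fg_\IR$ define the Schwartz function
\[
\cG[F](X)=\bigl(e^{-t(\Delta_x+\Delta_y)}F\bigr)(X)\;e^{\pi i\tau|x|^2-\pi i\bar\tau|y|^2}.
\]
Fix a minimal rational parabolic subgroup $P_0$, and choose $z_0$ so that a rational Levi subgroup of $P_0$ is stable under adjoints. Write $\fa_0$, $M_0$, $N_0$ for the attached objects and $2\rho(H)=\tr(\ad H|_{\fn_0})$. We will quote the following results.

\begin{thm}\label{thm:quoted}\hfill
\begin{enumerate}[label=(\alph*)]
\item \textup{(\cite{Vi}, \cite[Theorem 4.1]{Bo})} Let $F=F(x)$ be homogeneous of degree $d$, and let $\varphi$ run through the functions on $\Lambda^*/\Lambda$ for an even lattice $\Lambda\subset\fg(\IQ)$. Then $v^{b/2}\sum_X\varphi(X)\cG[F](g^{-1}X)$ transforms in $\tau$ with weight $d+\frac12(\dim\fk-b)$ under the Weil representation of $\Lambda$.
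\item \textup{(\cite{Bor})} There are finitely many $\Gamma$-classes of rational parabolic subgroups. The space $\Gamma\bs D$ is covered by finitely many $G(\IQ)$-translates of a Siegel set. This is the set of points $\omega e^Hz_0$ with $\omega$ in a compact subset of $N_0M_0(\IR)$, and $H\in\fa_0$ satisfying $\alpha(H)\geq-C$ for all simple roots $\alpha$. On it the volume element is $\asymp e^{-2\rho(H)}d\omega\,dH$, and $e^{-H}\omega e^H$ is bounded.
\item \textup{(\cite{BHC})} The semisimple elements of a $\Gamma$-stable lattice in $\fg(\IQ)$ with a given characteristic polynomial form finitely many $\Gamma$-orbits.
\item \textup{(\cite{Ha})} If $G(\IR)$ has compact centre, then $\chi(\Gamma)$ is the integral of the Gauss--Bonnet density over $\Gamma\bs D$.
\item \textup{(\cite{HC})} On a Cartan subalgebra $\mathfrak h$, with $\Pi$ the product of the positive roots, we have $\Delta_{\mathfrak h}(p\Pi)=(\Delta p)\Pi$.
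\end{enumerate}
\end{thm}

By (c), each coefficient of \eqref{eq:defH} is a finite sum. Applying (e) to $\fg$ and to $\fl_P$ gives
\begin{equation}\label{eq:HC}
\Delta_{\fl_P}(p\,d_P)=(\Delta p)\,d_P .
\end{equation}
A rational translate of the Siegel set is handled by conjugating $\Gamma$ and $\varphi$, so we will only write estimates on the Siegel set itself.

We now say what depth means in this paper. Let $\hE=E_2-3/(\pi v)$ be the completed Eisenstein series of weight two, so that $L\hE=3/\pi$.

\begin{defn}\label{def:depth}
Put $\hM^{-1}_k=0$. For $r\geq0$ let $\hM^r_k$ be spanned by the products $\hE^{\,j}F$, where $F$ is smooth, transforms with weight $k-2j$ under a congruence subgroup, grows at most polynomially at the cusps, and satisfies
\[
LF=\sqrt v\,\sum_i\overline{\theta_i}\,F_i
\]
for finitely many unary theta series $\theta_i$ of weight $1/2$ and $F_i\in\hM^{r-1}_{k-2j-3/2}$.
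\end{defn}

This is the recursive definition of Zagier and Zwegers (see \cite{BN}) with two changes. We allow only shadows of the kind that occurs for Hurwitz class numbers, and we give quasimodular forms depth zero.

\begin{lem}\label{lem:unique}
Each $F\in\hM^r_k$ is the restriction to $w=\bar\tau$ of a function $F(\tau,w)$ that is holomorphic for $\operatorname{Im}\tau>0>\operatorname{Im}w$. Locally uniformly in $\tau$, this function is bounded and continuous on $\operatorname{Im}w\leq0$ and has a limit $F^+(\tau)$ as $|w|\to\infty$. If $F^+=0$, then $F=0$.
\end{lem}
\begin{proof}
Extend $v$ as $(\tau-w)/2i$. The first two claims hold for $\hE$, so by induction on $r$ we may assume that $\partial_{\bar\tau}F$ is the restriction of $\frac i2v^{-3/2}\sum\overline{\theta_i(\bar w)}F_i(\tau,w)$. Since $\theta_i(\bar w)\ll1+|\operatorname{Im}w|^{-1/2}$, the integral of this function along the vertical ray from $-i\infty$ to $w$ converges. By dominated convergence it is bounded, continuous up to the real line, and tends to $0$ as $|w|\to\infty$. Its restriction to $w=\bar\tau$ differs from $F$ by a holomorphic function $F^+$.

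Modularity says that $F(\gamma\tau,\gamma w)$ is $F(\tau,w)$ times a nonzero factor independent of $w$. So if $F^+=0$, then $F(\tau,\cdot)$ vanishes at all the points $\gamma^{-1}\infty$. These are dense in $\IR$, and hence $F=0$.
\end{proof}

We call $F^+$ a \emph{mock modular form of weight $k$ and depth at most $r$}. By the lemma its \emph{completion} $F$ is unique.

\section{Gaussian Kernels and Error Functions}\label{sec:kernels}
\subsection{The kernel of the adjoint representation}
For $x\in\fk$ let $A(x)$ be the skew endomorphism $\ad x|_\fs$, and let $\delta(x)=\det A(x)$. The polynomial $\delta$ vanishes identically unless $G$ is of equal rank, and in that case $b$ is even. We write $\delta_M$ for the same polynomial for $M_P$, and $\adj$ for the adjugate matrix.

\begin{defn}\label{def:kernel}
For an invariant polynomial $p$ put
\[
f[p]=(2v)^{b/2}\,\cG[p(x)\delta(x)],\qquad
\Psi(x,y)=\adj A(x)\bigl(p(x)\,y-2t\,(\nabla_yp)(x)\bigr)\in\fs .
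\]
\end{defn}

The function $f[p]$ is $K$-invariant and $\Psi$ is $K$-equivariant. For $p=1$ they represent the pull-backs to $D$ of the Kudla--Millson form and of its primitive \cite{KM}, but we will verify what we need directly. For $Y\in\fs$ write $(Yf)(X)=\frac d{ds}f(e^{-sY}X)|_{s=0}$.

\begin{prop}\label{prop:lower}
If $Y_i$ is an orthonormal basis of $\fs$, then
\[
Lf[p]=\frac1{8\pi}f[\Delta p]+\frac v2\,(2v)^{b/2}\sum_iY_i\,\cG[\ip{Y_i}\Psi].
\]
\end{prop}
\begin{proof}
Invariance of $p$ means that $\ip{\nabla p(X)}{[Y,X]}=0$. At $X=x$ this gives $A(x)\nabla_yp=0$, so $\delta\,\nabla_yp=0$. Differentiating the same identity along $\fs$ gives $(\nabla_y^2p)A(x)=-A(\nabla_xp)$. Multiply by $\adj A(x)$ and take traces to get $\delta\,\Delta_yp=-\ip{\nabla_xp}{\nabla_x\delta}$. Hence on $\fk$ we have
\begin{equation}\label{eq:radial}
\Delta_x(p\delta)-\dv_x(p\nabla_x\delta)=\delta\,\Delta p .
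\end{equation}

The exponential factor in $\cG$ is $q^{Q(X)}e^{-2\pi v|y|^2}$. Using $Lt=-1/8\pi$ and $e^{-t\Delta_y}|y|^2=|y|^2-2bt$ we find
\begin{equation}\label{eq:Lf}
Lf[p]=(2v)^{b/2}\,\cG\Bigl[\frac1{8\pi}\Delta_x(p\delta)-2\pi v^2|y|^2p\delta\Bigr].
\end{equation}

To compute the action of $Y$ we may take $\tau=iv$, because $Q$ is invariant. In orthonormal coordinates,
\[
X_j\,\cG[F]=\cG[(X_j+2t\partial_j)F],\qquad \partial_j\,\cG[F]=-2\pi v\,\cG[(X_j-2t\partial_j)F].
\]
The operator $\ad Y$ is symmetric and exchanges $\fk$ and $\fs$, and $[Y,x]=-A(x)Y$. Therefore
\[
Y\,\cG[F]=-4\pi v\,\cG\bigl[\ip y{A(x)Y}F-4t^2\ip{\partial_y}{A(\partial_x)Y}F\bigr].
\]
Write $A(x)=\sum x_aA_a$. We have $\ip y{A(x)\Psi}=|y|^2p\delta$ and $\dv_y(A_a\Psi)=p\tr(A_a\adj A)=p\,\partial_a\delta$. It follows that
\[
\frac v2\sum_iY_i\,\cG[\ip{Y_i}\Psi]=\cG\Bigl[\frac1{8\pi}\dv_x(p\nabla_x\delta)-2\pi v^2|y|^2p\delta\Bigr].
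\]
Comparing this with \eqref{eq:Lf} and using \eqref{eq:radial} proves the claim.
\end{proof}

\begin{prop}\label{prop:const}
Let $P$ be maximal, $n=\dim\fn$ and $X=Z+hH_P\in\fl_P$. With the Euclidean measure on $\fn$ we have $\int_\fn f[p](X+U)\,dU=0$ and
\[
\int_\fn\cG[\ip{H_P}\Psi](X+U)\,dU=v^{-n/2}e^{-\pi i\bar\tau h^2}\,\cG\bigl[(h\,p_{P,0}-2t\,p_{P,1})\,\delta_M\bigr](Z).
\]
Here the right side is formed for $M_P$, with the polynomials restricted to $\fk\cap\fm_P$.
\end{prop}
\begin{proof}
Take an orthonormal basis $U_j$ of $\fn$ with $[H_P,U_j]=\lambda_jU_j$. The vectors $e_j=(U_j-U_j^*)/\sqrt2\in\fk$ and $e_j'=(U_j+U_j^*)/\sqrt2\in\fs$ form an orthonormal basis of $\fl_P^\perp$. Adding $U$ to $X$ multiplies the exponential factor in $\cG$ by $e^{-\pi v|U|^2}$. Integration against this Gaussian acts on polynomials as $v^{-n/2}\exp(2t\sum\partial_{U_j}^2)$. Since $\partial_{U_j}^2-\partial_{U_j^*}^2=2\partial_{e_j}\partial_{e'_j}$, we obtain
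\[
\int_\fn\cG[F](X+U)\,dU=v^{-n/2}\cG[F^P](X),\qquad F^P=\Bigl(e^{2t\sum_j\partial_{e_j}\partial_{e_j'}}F\Bigr)\Big|_{\fl_P}.
\]

For $x\in\fk\cap\fm_P$ the map $A(x)$ is block diagonal. It is zero on $H_P$, has determinant $\delta_M(x)$ on $\fs\cap\fm_P$, and acts on the $e_j'$ by the matrix $A_\fn$ of $\ad x|_\fn$. So $\delta(x)=0$, which gives the first claim. Also $\adj A(x)$ is $\delta_M(x)d_P(x)$ times the projection onto $H_P$. For $F=\ip{H_P}\Psi$ this yields
\[
F^P=\delta_M\,d_P\,(h\,p-2t\,\partial_hp)+2t\,p\sum_j\partial_{e_j}\ip{H_P}{\adj A\;e_j'},
\]
with all polynomials on the right evaluated at $x$.

By Cramer's rule, $\ip{H_P}{\adj A(x+\epsilon e_j)\,e'_j}$ is the determinant of $A(x+\epsilon e_j)$ with its $H_P$-column replaced by $e_j'$. As $[H_P,e_j]=\lambda_je_j'$, the only nonzero entry in the $H_P$-row of this matrix is $\epsilon\lambda_j$, in the column of $e_j'$. The determinant is therefore $-\epsilon\lambda_j\delta_M(\adj A_\fn)_{jj}+O(\epsilon^2)$. On the other hand,
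\begin{equation}\label{eq:dh}
\sum_j\lambda_j(\adj A_\fn)_{jj}=\partial_hd_P(x).
\end{equation}
Thus $F^P=\delta_M\bigl(h\,p\,d_P-2t\,\partial_h(p\,d_P)\bigr)$, as required.
\end{proof}

Let $W$ be a standard Gaussian vector in $\fk$, so that $e^{-t\Delta_x}F(x)=\IE\,F(x+i\sqrt{2t}\,W)$.

\begin{lem}\label{lem:euler}
For even $b$ the Gauss--Bonnet density of $D$ is $(-2\pi)^{-b/2}\,\IE\,\delta(W)$.
\end{lem}
\begin{proof}
Let $\omega_a$ and $\omega_a'$ be the two-forms of $A_a$ in two copies of the exterior algebra of $\fs$. The curvature of $D$ is $-A([Y,Y'])$. So the density is $(2\pi)^{-b/2}$ times the top coefficient of $\exp(-\sum\omega_a\omega_a')$. Since $\det=\mathrm{Pf}^{\,2}$, the number $\IE\,\delta(W)$ is the top coefficient of
\[
\IE\exp\Bigl(\sum W_a(\omega_a+\omega_a')\Bigr)=\exp\Bigl(\frac12\sum(\omega_a+\omega_a')^2\Bigr).
\]
The Jacobi identity gives $\sum\omega_a^2=0$, and the lemma follows.
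\end{proof}

\subsection{Error functions of parabolic subgroups}
Let $r=\dim\fa_P$, let $\alpha_1,\dots,\alpha_r$ be the simple roots of $\fa_P$ in $\fn$, and let $\varpi_1,\dots,\varpi_r\in\fa_P$ be the dual basis. For $S\subseteq[r]=\{1,\dots,r\}$, the $|S|$-tuple error function of the vectors $\varpi_j$, $j\in S$, is
\[
E_S(H)=\int_{\fa_P}e^{-\pi|H-H'|^2}\prod_{j\in S}\sign\ip{\varpi_j}{H'}\,dH'.
\]
By \cite[Propositions 3.8 and 3.9]{Na}, away from the walls $\alpha_j(H)=0$ the complementary $r$-tuple error function is
\begin{equation}\label{eq:Mr}
M_r(H)=\sum_{S\subseteq[r]}\varepsilon_{[r]\setminus S}(H)\,E_S(H),\qquad \varepsilon_T(H)=\prod_{j\in T}\bigl(-\sign\alpha_j(H)\bigr),
\end{equation}
and for $r\geq1$ we have $M_r(sH)\to0$ as $s\to\infty$.

Lattice points do lie on the walls, so we extend the definition by keeping this last property; compare \cite{AC}. Put $\varepsilon_\emptyset=1$. Recursively, let $\varepsilon_T(H)$ for $T\subsetneq[r]$ be the number attached to the family $(\alpha_j)_{j\in T}$ and to the projection of $H$ onto its span. Then let $\varepsilon_{[r]}(H)$ be the unique number for which $\sum_S\varepsilon_{[r]\setminus S}(H)E_S(sH)\to0$. Off the walls this agrees with \eqref{eq:Mr}.

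\begin{defn}\label{def:K}
Put $\sigma_H(H')=\sum_S\varepsilon_{[r]\setminus S}(H)\prod_{j\in S}\sign\ip{\varpi_j}{H'}$. We define an invariant polynomial in $Z\in\fm_P$ by
\[
K_{P,H}[p](Z)=2^{-r}(2v)^{r/2}\,e^{-t\Delta_{\fm_P}}\int_{\fa_P}(p\,d_P)(Z+H')\,\sigma_H(H')\,e^{-2\pi v|H-H'|^2}\,dH'.
\]
\end{defn}

In short, $K_{P,H}[p]$ is $2^{-r}e^{-t\Delta_{\fl_P}}(p\,d_P\,\sigma_H)$ evaluated at $Z+H$. For $P=G$ it is $e^{-t\Delta}p$. Off the walls it equals
\[
2^{-r}\,(p\,d_P)(X-2t\nabla^B)\,M_r(\sqrt{2v}\,H),\qquad X=Z+H,
\]
where $\nabla^B$ is the gradient for $B$ on $\fl_P$. So it is a polynomial differential operator applied to $M_r$.

\begin{prop}\label{prop:K}
Let $P_1,\dots,P_r$ be the maximal parabolic subgroups containing $P$, numbered so that $H_{P_j}=\varpi_j/|\varpi_j|$. Write $H=h_jH_{P_j}+H^j$ orthogonally, and let $P^j$ be the parabolic subgroup of $M_{P_j}$ determined by $P$. Then
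\begin{equation}\label{eq:Kode}
v^2\partial_vK_{P,H}[p]=\frac1{8\pi}K_{P,H}[\Delta p]+\sqrt{2v}\sum_{j=1}^re^{-2\pi vh_j^2}\,K_{P^j,H^j}\Bigl[\frac{vh_j}2p_{P_j,0}-\frac1{8\pi}p_{P_j,1}\Bigr].
\end{equation}
If $r\geq1$, then $K_{P,H}[p]\to0$ as $v\to\infty$. For $v$ bounded below, the coefficients of $K_{P,H}[p]$ are $O\bigl((1+|H|)^Ce^{-2\pi v|H|^2}\bigr)$.
\end{prop}
\begin{proof}
Let $u=p\,d_P$. The left side of \eqref{eq:Kode} is $\frac1{8\pi}2^{-r}e^{-t\Delta_{\fl_P}}\Delta_{\fl_P}(u\sigma_H)$. The hyperplane $\varpi_j^\perp$ is $\fa_{P^j}$, and the jump of $\sigma_H$ across it is $2\sigma_{H^j}$. Let $\boldsymbol\delta_j$ be the Dirac distribution in the coordinate normal to this hyperplane. Then $\nabla\sigma_H=2\sum_jH_{P_j}\,\boldsymbol\delta_j\otimes\sigma_{H^j}$. Since $B$ is negative definite on $\fa_P$,
\[
\Delta_{\fl_P}(u\sigma_H)=(\Delta_{\fl_P}u)\,\sigma_H-2\sum_j\bigl(p_{P_j,1}\,\boldsymbol\delta_j+p_{P_j,0}\,\boldsymbol\delta_j'\bigr)\,d_{P^j}\,\sigma_{H^j}.
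\]
Here we used $d_P=d_{P_j}d_{P^j}$ and the fact that $d_{P^j}$ does not depend on the normal coordinate. The heat operator sends $\boldsymbol\delta_j$ to $\sqrt{2v}\,e^{-2\pi vh_j^2}$, and it sends $\boldsymbol\delta'_j$ to $-4\pi vh_j$ times this. Together with \eqref{eq:HC} we get \eqref{eq:Kode}.

Expand $u(Z+H')$ around $H'=H$. The constant term contributes a multiple of $M_r(\sqrt{2v}H)$, which tends to $0$, and the other terms contribute $O(v^{-1/2})$. Finally, the bound follows by integrating \eqref{eq:Kode} from $v$ to $\infty$, using induction on $r$ and on $\deg p$. The terms with $p_{P_j,0}$ are handled by $\int_v^\infty|h|s^{-1/2}e^{-2\pi sh^2}ds\ll e^{-2\pi vh^2}$.
\end{proof}

\section{Class Number Series of Higher Depth}\label{sec:main}
\begin{thm}\label{thm:main}
Let $G$ be of equal rank, $\varphi$ a test function and $p$ a homogeneous invariant polynomial.
\begin{enumerate}[label=(\alph*)]
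\item The series $\cH_G[\varphi,p]$ converges on the upper half plane. It is a mock modular form of weight $\frac12\dim G+\deg p$ and of depth at most the rational rank of $G$. Its completion $\hH_G[\varphi,p]$ transforms in $\varphi$ under the Weil representation.
\item The completion is
\begin{equation}\label{eq:completion}
\hH_G[\varphi,p]=\sum_{P}\ \sum_{H\in\fa_P(\IQ)}q^{Q(H)}\,\cH_{M_P}\bigl[\varphi_{P,H},K_{P,H}[p]\bigr],
\end{equation}
where $P$ runs over the $\Gamma$-classes of rational parabolic subgroups, including $G$.
\item It satisfies the holomorphic anomaly equation
\begin{equation}\label{eq:anomaly}
L\hH_G[\varphi,p]=\frac1{8\pi}\hH_G[\varphi,\Delta p]-\frac{\sqrt{2v}}{8\pi}\sum_P\sum_he^{-\pi i\bar\tau h^2}\,\hH_{M_P}[\varphi_{P,h},\,p\,\partial_hd_P],
\end{equation}
where $P$ runs over the $\Gamma$-classes of maximal rational parabolic subgroups with $M_P$ of equal rank, and $p\,\partial_hd_P$ is restricted to $\fm_P$.
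\item If $G$ is split over $\IQ$, $\varphi\geq0$ and $\varphi(0)>0$, then the depth of $\cH_G[\varphi,1]$ is exactly the rank of $G$.
\end{enumerate}
\end{thm}

For the induction we allow any $G$ as in Section \ref{sec:prelim}. We \emph{define}
\begin{equation}\label{eq:integral}
\hH_G[\varphi,p]=\int_{\Gamma\bs D}\ \sum_{X\in\fg(\IQ)}\varphi(X)\,f[p](g^{-1}X)\,dz,\qquad z=gz_0 ,
\end{equation}
which is zero unless $G$ is of equal rank. We will show that this integral converges, compute its image under $L$, and find the limits of its Fourier coefficients.

Fix a $\Gamma$-stable lattice $\Lambda$ containing the support of $\varphi$, and put $\hgt(z)=1+\max_{0\neq X\in\Lambda}|X|_z^{-1}$. On the Siegel set we have $|X|_z\asymp|e^{-H}X|$, so $e^{c|H|}\ll\hgt(z)\ll e^{C|H|}$ for some $c,C>0$. For $R\geq1$ the number of $X\in\Lambda$ with $|X|_z\leq R$ is $O(R^{\dim G}e^{2\rho(H)})$ there. Hence for fixed $R$ and $T\geq2$,
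\begin{equation}\label{eq:count}
\int_{\Gamma\bs\{\hgt\leq T\}}\#\{X\in\Lambda:|X|_z\leq R\}\,dz\ll(\log T)^{\dim\fa_0}.
\end{equation}
Let $V_P(z)$ be the volume of $(\Gamma\cap N)\bs N(\IR)$ for the measure given by $|\cdot|_z$ on $\fn$.

\begin{lem}\label{lem:poisson}
Let $P$ be the standard maximal parabolic subgroup attached to a simple root $\alpha$, and fix $c,C>0$. There is a Schwartz seminorm $\|\cdot\|$ with the following property. If $g=\omega e^H$, the point $z=gz_0$ lies in the Siegel set and $\alpha(H)\geq c|H|$, then every Schwartz function $f$ satisfies
\[
\Bigl|\sum_{X\in\fg(\IQ)}\varphi(X)f(g^{-1}X)-\frac1{V_P(z)}\sum_{X\in\fl_P(\IQ)}\varphi_P(X)\int_\fn f(g^{-1}X+U)\,dU\Bigr|\leq\|f\|\,e^{-C|H|}.
\]
\end{lem}
\begin{proof}
Every weight $\lambda$ of $\fa_0$ in $\fn$ satisfies $\lambda(H)\geq\alpha(H)-O(1)$. So $|X|_z\gg e^{c|H|}$ for $X\in\Lambda\setminus\fp$, and by the count above these $X$ contribute an admissible error.

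On each coset of $\fn$ in $\fp$ apply Poisson summation. The lattice $g^{-1}\Lambda_\fn$ has a basis of length $O(e^{-c|H|})$, so its dual lattice has minimum $\gg e^{c|H|}$. The nonzero frequencies therefore save any desired power of $e^{|H|}$. The inverse covolume and the sum over the cosets cost only a fixed power. The zero frequency gives the stated main term.
\end{proof}

For large $|H|$ some simple root satisfies $\alpha(H)\geq c|H|$. By Proposition \ref{prop:const} the main term vanishes for $f[p]$ and for its derivatives in $\tau$ and $\bar\tau$. So the integrand of \eqref{eq:integral} decays faster than any power of $\hgt(z)$. It follows that $\hH_G[\varphi,p]$ is smooth and grows at most polynomially as $v\to\infty$. Since $\deg\delta=b$, Theorem \ref{thm:quoted}(a) shows that it has the weight and transformation law stated in Theorem \ref{thm:main}(a).

To apply the divergence theorem we need a truncation. For a maximal rational parabolic subgroup $P$ put
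\[
\ell_P(z)=-\frac{\log V_P(z)}{\tr(\ad H_P|_\fn)}.
\]
Its gradient at $gz_0$, for $g\in P(\IR)$, is the unit vector $g_*H_P$.

\begin{lem}\label{lem:trunc}
There are numbers $\kappa_P>0$, depending only on the $G(\IQ)$-conjugacy class of $P$, such that the following hold for large $T$.
\begin{enumerate}[label=(\alph*)]
\item The set $D_T=\{z:\ell_P(z)\leq T\kappa_P+1\text{ for all }P\}$ is compact modulo $\Gamma$. The sets $\{\ell_P\geq0\}$ form a locally finite family.
\item Let $z\in D_T$ with $\ell_P(z)\geq T\kappa_P$. Modulo $\Gamma\cap P$, and after one of finitely many rational conjugations, $P$ is standard, attached to a simple root $\alpha$, and $z=\omega e^Hz_0$ lies in a fixed Siegel set with $\alpha(H)\gg T\gg|H|$.
\item Let $z_T$ lie on a fixed gradient line of $\ell_P$, with $\ell_P(z_T)=T\kappa_P+O(1)$. Then for large $T$ we have $\ell_{P'}(z_T)\leq T\kappa_{P'}$ for all $P'\neq P$.
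\end{enumerate}
\end{lem}
\begin{proof}
This is proved in Appendix \ref{app}.
\end{proof}

\begin{prop}\label{prop:anomaly}
For every $G$ we have
\begin{align*}
L\hH_G[\varphi,p]={}&\frac1{8\pi}\hH_G[\varphi,\Delta p]\\
&+\sqrt{2v}\sum_P\sum_he^{-\pi i\bar\tau h^2}\,\hH_{M_P}\Bigl[\varphi_{P,h},\,\frac{vh}2p_{P,0}-\frac1{8\pi}p_{P,1}\Bigr],
\end{align*}
where $P$ runs over the $\Gamma$-classes of all maximal rational parabolic subgroups.
\end{prop}
\begin{proof}
Define a vector field on $\Gamma\bs D$ by $\Xi(gz_0)=g_*\sum_X\varphi(X)\cG[\Psi](g^{-1}X)$. By Proposition \ref{prop:lower},
\[
L\hH_G[\varphi,p]-\frac1{8\pi}\hH_G[\varphi,\Delta p]=\frac v2(2v)^{b/2}\int_{\Gamma\bs D}\dv\Xi ,
\]
and the integral converges absolutely. Let $\eta$ be smooth and non-increasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. By Lemma \ref{lem:trunc}(a), the function $\prod_P\eta(\ell_P-T\kappa_P)$ is smooth with compact support on $\Gamma\bs D$, and it tends to $1$ as $T\to\infty$. Insert it, integrate by parts and unfold:
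\[
\int_{\Gamma\bs D}\dv\Xi=\lim_{T\to\infty}\sum_{P\bmod\Gamma}\int_{(\Gamma\cap P)\bs D}-\eta'(\ell_P-T\kappa_P)\,\ip{\nabla\ell_P}\Xi\prod_{P'\neq P}\eta(\ell_{P'}-T\kappa_{P'}).
\]
By Lemmas \ref{lem:trunc}(b) and \ref{lem:poisson}, we may replace $\ip{\nabla\ell_P}\Xi$ by its main term for $f=\cG[\ip{H_P}\Psi]$.

Each level set of $\ell_P$ in $(\Gamma\cap P)\bs D$ is a Riemannian fibration over the locally symmetric space of $\Gamma_M$. Its fibres have volume $2^{-n/2}V_P(z)$, because the projection $\fn\to\fs$ divides lengths by $\sqrt2$. The main term is constant on the fibres. By Proposition \ref{prop:const} its integral over the fibre above the point given by $m\in M_P(\IR)$ is
\[
(2v)^{-n/2}\sum_he^{-\pi i\bar\tau h^2}\sum_Z\varphi_{P,h}(Z)\,\cG\bigl[(h\,p_{P,0}-2t\,p_{P,1})\delta_M\bigr](m^{-1}Z).
\]
This does not depend on the level. It is integrable in $m$, because \eqref{eq:integral} converges absolutely for $M_P$ and only finitely many different functions $\varphi_{P,h}$ occur.

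Identify the level sets with each other along the gradient lines. By Lemma \ref{lem:trunc}(c) the product over $P'$ tends pointwise to $1$. Now use dominated convergence, $\int-\eta'=1$, and $b=1+n+\dim(\fs\cap\fm_P)$.
\end{proof}

\begin{prop}\label{prop:limit}
Write $\hH_G[\varphi,p]=\sum_mc_m(v)q^m$. As $v\to\infty$, $c_m(v)$ tends to the coefficient of $q^m$ in $\cH_G[\varphi,p]$.
\end{prop}
\begin{proof}
We may assume that $G$ is of equal rank. Constants in this proof may depend on $m$. We have $c_m(v)=\int_{\Gamma\bs D}\sum_{Q(X)=m}\varphi(X)k_v(g^{-1}X)\,dz$ with
\[
k_v(x+y)=(2v)^{b/2}e^{-2\pi v|y|^2}\,\IE\,(p\delta)(x+i\sqrt{2t}\,W).
\]

\emph{Step 1: two truncations.} Choose $\psi\in C_c^\infty(\IR)$ with $\psi(m)=1$ that vanishes at all other values of $Q$ on $\Lambda$. The Schwartz seminorms of $k_v\cdot(\psi\circ Q)$ grow polynomially in $v$. Its constant terms vanish, because $Q$ is constant on the cosets of $\fn$ in $\fp$. By Lemma \ref{lem:poisson} the integrand of $c_m$ is $O(v^C\hgt(z)^{-1})$. Up to $o(1)$ we may therefore restrict the integral to $\hgt(z)\leq v^{C+1}$.

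In this region lattice point counts are polynomial in $v$. So we may also discard all terms for which $g^{-1}X=x+y$ has $|y|>\epsilon$, where $\epsilon=v^{-1/2}\log v$.

\emph{Step 2: Jordan decomposition.} The remaining $X$ have bounded norm $|X|_z^2=2m+2|y|^2$. Hence their characteristic polynomials lie in a fixed finite set. In a suitable orthonormal basis of $V_{\mathbb C}$ we have $g^{-1}X=\mathrm{diag}(\lambda_i)+R$ with $R$ strictly upper triangular, and then
\[
\nu^{-1}|y|^2=\sum(\operatorname{Re}\lambda_i)^2+\tfrac12\tr RR^* .
\]
So for large $v$ all $\lambda_i$ are purely imaginary, and $R=O(\epsilon)$.

Let $X=S+U$ be the Jordan decomposition. The semisimple part $S$ is a rational polynomial in $X$, and this polynomial depends only on the characteristic polynomial of $X$. Thus $S$ is elliptic and $g^{-1}S=\mathrm{diag}(\lambda_i)+O(\epsilon)$. After enlarging $\Lambda$ once, we also have $S,U\in\Lambda$. It follows that $|U|_z$ and the $\fs$-component of $g^{-1}S$ are $O(\epsilon)$. By Theorem \ref{thm:quoted}(c) only finitely many $\Gamma$-orbits of $S$ occur. We fix one and unfold its contribution to $\Gamma_S\bs D$.

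The centralizer $G_S$ contains a compact maximal torus over $\IR$, so its centre is compact. Its symmetric space $D_S=\{gz_0:g^{-1}S\in\fk\}$ has even dimension $b_S$, and $\Gamma_S\bs D_S$ has finite volume. Write $z=g'e^\xi z_0$, where $z'=g'z_0$ is the point of $D_S$ nearest to $z$. Then $S'=g'^{-1}S\in\fk$, and $\xi\in\fs$ is orthogonal to $\ker A(S')$. The components of $e^{-\xi}S'$ are
\begin{equation}\label{eq:tube}
x=\cosh(\ad\xi)S',\qquad y=-\sinh(\ad\xi)S' .
\end{equation}
Since $\ad\xi$ is symmetric, $|y|\geq|[\xi,S']|\gg|\xi|$. So only the tube $|\xi|\ll\epsilon$ contributes. On it the volume element is $(1+O(\epsilon))\,dz'\,d\xi$.

\emph{Step 3: the terms with $U\neq0$.} The polynomial $\delta$ vanishes to order $b_S$ at $S'$, so each term is $O(v^{b/2}\epsilon^{b_S})$. The cross-section of the tube has volume $O(\epsilon^{b-b_S})$. The total contribution is therefore
\[
\ll(\log v)^b\int\#\{0\neq U\in\Lambda\cap\fg_S:|U|_{z'}\ll\epsilon\}\,dz',
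\]
where the integral is over the part of $\Gamma_S\bs D_S$ with $\hgt\ll v^{C+1}$.

Fix $c_0>0$ so small that every $U\in\Lambda$ with $|U|_{z'}\leq c_0$ is nilpotent. This is possible because the characteristic polynomials have bounded denominators. If the set being counted is not empty, translate it by well separated multiples of one of its elements. This shows that its size is $O(\epsilon)$ times $\#\{U\in\Lambda\cap\fg_S:|U|_{z'}\leq c_0\}$.

Now thicken $D_S$ to the tube $|\xi|\leq1$, on which $|S+U|_z$ is bounded for all these $U$, and fold back to $\Gamma\bs D$. The element $S+U$ determines $S$ and $U$, so \eqref{eq:count} applies. The contribution is $O(\epsilon\,(\log v)^{b+\dim\fa_0})$, which tends to $0$.

\emph{Step 4: the term $X=S$.} By \eqref{eq:tube} the integrand is $O\bigl(v^{b/2}(|\xi|+v^{-1/2})^{b_S}e^{-cv|\xi|^2}\bigr)$. So we may substitute $\xi=\xi'/\sqrt{2v}$ and use dominated convergence. Let $A'$ be the restriction of $A(S')$ to the orthogonal complement of its kernel, and let $\delta_S$ be the polynomial $\delta$ of the centralizer of $S'$. The compression of $A(W)$ to $\ker A(S')$ depends only on the projection $W_S$ of $W$ to that centralizer. As $x=S'+O(1/v)$, expanding the determinant in blocks gives
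\[
\delta(x+i\sqrt{2t}\,W)=(-2t)^{b_S/2}\bigl(\det A'\cdot\delta_S(W_S)+o(1)\bigr).
\]
The Gaussian factor tends to $e^{-\pi|A'\xi'|^2}$, whose integral is $1/\det A'$. Since $4vt=1/2\pi$, the limit is
\[
\varphi(S)\,p(S)\,(-2\pi)^{-b_S/2}\,\IE\,\delta_S(W_S)\,\vol(\Gamma_S\bs D_S).
\]
By Lemma \ref{lem:euler} and Theorem \ref{thm:quoted}(d) this equals $\varphi(S)p(S)\chi(\Gamma_S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(b) We prove \eqref{eq:completion} and the convergence of $\cH_G$ for all $G$, of equal rank or not, by induction on $\dim G$ and then on $\deg p$. Let $R[p]$ be the sum of the terms with $P\neq G$. Since $|q^{Q(H)}|=e^{\pi v|H|^2}$, Proposition \ref{prop:K} and the induction hypothesis show that $R[p]$ converges and may be differentiated termwise. They also show that its coefficient of each $q^m$ tends to $0$ as $v\to\infty$.

Apply \eqref{eq:Kode} to $R[p]$. The $\Gamma$-classes of pairs $P\subseteq P_j$ with $P_j$ maximal correspond to the $\Gamma$-classes of $P_j$ together with the $\Gamma_M$-classes of parabolic subgroups $P^j$ of $M_{P_j}$. Using \eqref{eq:completion} for $M_{P_j}$, we find that $LR[p]-\frac1{8\pi}R[\Delta p]$ is the double sum in Proposition \ref{prop:anomaly}. By \eqref{eq:completion} for $\Delta p$, the function
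\[
\hH_G[\varphi,p]-R[p]-\cH_G[\varphi,e^{-t\Delta}p-p]
\]
is then annihilated by $L$. Being holomorphic and periodic, it has a convergent $q$-expansion. Letting $v\to\infty$ in each coefficient and using Proposition \ref{prop:limit}, we see that this expansion is $\cH_G[\varphi,p]$.

(c) In Proposition \ref{prop:anomaly} only those $P$ with $M_P$ of equal rank contribute. For them $b$ and $\dim(\fs\cap\fm_P)$ are both even, so $\dim\fn$ is odd. For $x\in\fk\cap\fm_P$ the map $\ad x|_\fn$ is skew, and hence $d_P(x)=0$. As $\fk\cap\fm_P$ contains a Cartan subalgebra of $\fm_P$, the polynomial $d_P$ vanishes on $\fm_P$. Therefore $p_{P,0}=0$ and $p_{P,1}=p\,\partial_hd_P$.

(a) The function $\varphi_{P,h}$ is periodic in $h$. So the double sum in \eqref{eq:anomaly} is a finite sum of conjugated unary theta series of weight $1/2$ times completions for the groups $M_P$. The rational rank of $M_P$ is one less than that of $G$. Put
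\[
F[p]=\sum_{j\geq0}\frac1{j!}\Bigl(-\frac{\hE}{24}\Bigr)^j\hH_G[\varphi,\Delta^jp],
\qquad\text{so that}\qquad
\hH_G[\varphi,p]=\sum_{j\geq0}\frac1{j!}\Bigl(\frac{\hE}{24}\Bigr)^jF[\Delta^jp].
\]
In $LF[p]$ all terms cancel except those with theta series. By induction on the rational rank $r$ we get $\hH_G[\varphi,p]\in\hM^r_k$, where $k=\frac12\dim G+\deg p$. The Fourier coefficients of the extension in Lemma \ref{lem:unique} are the analytic continuations $c_m((\tau-w)/2i)$. Hence its holomorphic part is $\cH_G[\varphi,p]$, by Proposition \ref{prop:limit}.

(d) For $F\in\hM^r_k$ we can write $LF=F_0+\sqrt v\sum\overline{\theta_i}F_i$ with $F_0\in\hM^r_{k-2}$ and $F_i\in\hM^{r-1}_{k-3/2}$. Define
\[
\partial_0F=F_0,\qquad \partial_1F=\sum\overline{\theta_i(i\infty)}\,F_i .
\]
To see that these are well defined, suppose that $F_0+\sqrt v\sum\overline{\theta_i}F_i=0$. Divide by $\sqrt v$ and let $w\to-i\infty$. Lemma \ref{lem:unique} gives $\sum\overline{\theta_i(i\infty)}F_i=0$. Then $F_0$ decays exponentially as $w\to-i\infty$, and so $F_0=0$ by the same lemma.

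On the direct sum of all weights, the operator $\partial=-4\sqrt2\,\pi\,\partial_1e^{8\pi\partial_0}$ lowers the depth by one. By \eqref{eq:anomaly},
\begin{equation}\label{eq:symbol}
\partial\,\hH_G[\varphi,p]=\sum_P\hH_{M_P}\bigl[\varphi_{P,0},\,(e^\Delta p)\,\partial_hd_P\bigr].
\end{equation}
Suppose that $p\neq0$ is non-negative on $\fk$. Then it is non-negative on the compact form $\fk\oplus i\fs$, each element of which is conjugate into $\fk$. There $B$ is positive definite, so $e^\Delta$ is convolution with a Gaussian and $e^\Delta p>0$. By \eqref{eq:dh} we have $\partial_hd_P\geq0$ on $\fk\cap\fm_P$, since the principal minors of a real skew matrix are non-negative. Moreover $\varphi_{P,0}\geq0$ and $\varphi_{P,0}(0)>0$.

If $G$ is split of rank $r$, then after $r$ applications of \eqref{eq:symbol} all the groups are trivial. So $\partial^r\hH_G[\varphi,1]$ is a sum of non-negative constants. One of them is positive, provided that every nontrivial split group of equal rank has a maximal $P$ with $M_P$ of equal rank and $\partial_hd_P\neq0$ on $\fm_P$.

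A split group is of equal rank exactly when its Weyl group contains $-1$. Take a root $\beta$, and let $\fn$ be spanned by the roots that make an acute angle with $\beta$. The Weyl group element $-s_\beta$ fixes $\beta$, so it is a product of reflections in roots orthogonal to $\beta$. It acts as $-1$ on $\beta^\perp$. Hence those roots span $\beta^\perp$, so that $P$ is maximal and $M_P$ is of equal rank. On $\beta^\perp$ the polynomial $\partial_hd_P$ is $\beta(H_P)$ times the product of the other roots in $\fn$, which is not zero. Thus $\partial^r\hH_G[\varphi,1]\neq0$ and $\hH_G[\varphi,1]\notin\hM_k^{r-1}$. Since completions are unique, the depth is exactly $r$.
\end{proof}

\begin{rem}
If no maximal rational parabolic subgroup has $M_P$ of equal rank, then $\cH_G[\varphi,1]$ is a holomorphic modular form. This holds for all anisotropic groups, and for all restrictions of scalars from totally real fields other than $\IQ$.
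\end{rem}

\textbf{Example.} Let $G$ be the split group $E_8$ and $\Gamma=E_8(\IZ)$, and let $B$ be $-\frac1{60}$ times the Killing form. The Chevalley lattice is even and unimodular of signature $(120,128)$. So its class number series is a mock modular form of weight $124$ and depth exactly $8$ on $\mathrm{SL}_2(\IZ)$.

\smallskip
\textbf{Example.} Let $\Gamma=\mathrm{Sp}_{2g}(\IZ)$ and $\nu=1$. Let $\Lambda$ consist of the matrices $X=JT$, where $J$ is the standard symplectic matrix and $T$ is symmetric and integral with even diagonal. Thus $\Lambda$ is the lattice of integral quadratic forms in $2g$ variables. Let $H_g(n)$ be the coefficient of $q^n$ in \eqref{eq:intro}.

A regular elliptic $X$ fixes a single point of the Siegel half space. It therefore defines a principally polarized abelian variety with complex multiplication, together with an endomorphism that is skew for the Rosati involution. This pair is counted with weight one over the order of its automorphism group. The lattice $\Lambda$ has level $4$, so $\sum H_g(n)q^n$ is mock modular on $\Gamma_0(4)$, of weight $g^2+g/2$ and depth exactly $g$. We write $\hH_g$ for its completion.

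For $g=1$ we have $H_1(n)=H(n)$. For the Borel subgroup, $h\in\sqrt2\,\IZ$, $\partial_hd_P=\sqrt2$, $\varphi_P=\frac12$ and $|\Gamma_M|=2$. So \eqref{eq:anomaly} becomes $L\hH_1=-\frac{\sqrt v}{16\pi}\,\overline\theta$ with $\theta=\sum_{j\in\IZ}q^{j^2}$. This is Zagier's theorem.

For $g=2$ there are two classes of maximal parabolic subgroups. In both cases $\fm_P=\mathfrak{sl}_2$, and its lattice points are binary forms, of discriminant $-N$ say. The data are as follows.
\[
\begin{array}{c|ccccc}
 & h & Q|_{\fm_P} & \partial_hd_P & \varphi_P & [\Gamma_M:\mathrm{SL}_2(\IZ)]\\\hline
\text{Klingen} & \sqrt2\,\IZ & N & \sqrt2\,N & 1/2 & 2\\
\text{Siegel} & N+2\IZ & N/2 & N & 1/4 & 2
\end{array}
\]
For $\mu=0,1$ let $\theta_\mu=\sum_{j\equiv\mu\,(2)}q^{j^2}$, and let $F_\mu$ be the completion of $\sum_{N\equiv-\mu\,(4)}NH(N)q^N$. Then
\begin{equation}\label{eq:Sp4}
L\hH_2=-\frac{\sqrt v}{16\pi}\,\overline{\theta(\tau)}\,(F_0+F_1)(\tau)-\frac{\sqrt{2v}}{64\pi}\sum_{\mu=0,1}\overline{\theta_\mu(\tau/2)}\,F_\mu(\tau/2).
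\end{equation}

\begin{cor}\label{cor:Sp4}
Let $\chi_4$ be the odd character modulo $4$, let $\sum a(n)q^n=\eta(\tau)^4\eta(2\tau)^2\eta(4\tau)^4$ with $\eta$ the Dedekind function, and put
\[
\Sigma(n)=\sum_{j\in\IZ}H(n+j^2)\,\frac{\bigl(\sqrt{n+j^2}-|j|\bigr)^4}{\sqrt{n+j^2}} .
\]
There is a constant $c$ such that for all $n\geq1$,
\[
H_2(n)+\frac{\Sigma(n)}{16}+\frac{\Sigma(2n)}{64}=\frac1{1800}\sum_{d\mid n}\bigl(4\chi_4(n/d)-\chi_4(d)\bigr)d^4+c\,a(n).
\]
\end{cor}
\begin{proof}
By \eqref{eq:completion}, $\hH_2$ is a constant plus $O(v^{-1/2})$ at each cusp. Its holomorphic projection (see \cite[IV.5]{GZ}) lies in $M_5(\Gamma_0(4),\chi_4)$, has the same constants at the cusps, and has $n$-th coefficient $\frac16(4\pi n)^4\int_0^\infty c_n(v)e^{-4\pi nv}v^3dv$.

For $N>0$ the coefficient of $q^N$ in $F_0+F_1$ is $H(N)(N-\frac3{8\pi v})$. Integrate by parts, insert \eqref{eq:Sp4}, and use the following identity, in which $N=n+j^2$ and $j$ is real:
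\[
\int_0^\infty\Bigl(N-\frac3{2s}\Bigr)\Bigl(1-e^{-ns}\sum_{i=0}^3\frac{(ns)^i}{i!}\Bigr)e^{-j^2s}\,\frac{ds}{s^{3/2}}=\sqrt\pi\,\frac{(\sqrt N-|j|)^4}{2\sqrt N}.
\]
This shows that the $n$-th coefficient of the projection is the left side of the claim.

The constant at $\infty$ is $\chi(\mathrm{Sp}_4(\IZ))=\zeta(-1)\zeta(-3)=-1/1440$. The lattice $\Lambda$ has signature $(4,6)$ and $|\Lambda^*/\Lambda|=2^{14}$. So the ratio of the constants at $0$ and $\infty$ is $-\frac14$ times the same ratio for $\theta^{10}$. The Eisenstein part of $\theta^{10}$ has coefficients $\frac45\sum_{d\mid n}(\chi_4(d)+16\chi_4(n/d))d^4$, and the two summands belong to the cusps $\infty$ and $0$ respectively. This determines the Eisenstein part of the projection. The cusp forms in $M_5(\Gamma_0(4),\chi_4)$ are the multiples of $\sum a(n)q^n$.
\end{proof}

The corollary gives a check on the signs and constants in Theorem \ref{thm:main}. Direct enumeration gives $H_2(1)=0$, $H_2(2)=-1/24$ and $H_2(3)=-1/36$. The case $n=1$ fixes $c\approx0.0001734$. Evaluating the series $\Sigma$ numerically then gives $-0.0417$ for $H_2(2)$ and $-0.0278$ for $H_2(3)$, in agreement with the enumeration.

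\section{Discussion}\label{sec:discussion}
The $r$-tuple error functions were introduced to complete theta series on polyhedral cones. Theorem \ref{thm:main} shows that they also complete class number series, with the cones supplied by root systems and the depth by the rank. We have proved that the depth is exact only for split groups, and only in the sense of Definition \ref{def:depth}. In general \eqref{eq:anomaly} bounds it by the length of the longest chain of Levi factors of equal rank, and we expect this bound to be attained.

For $\mathrm{SL}_2$, the series $\cH_G$ is also the numerator of the rank two Vafa--Witten partition function of $\mathbb P^2$. In higher rank the weights differ, although the anomaly equations of \cite{AMP} have the same recursive shape over Levi subgroups as \eqref{eq:anomaly}. We do not know a common explanation. The series $\Sigma(n)$ in Corollary \ref{cor:Sp4} closely resemble the Fourier coefficients found in \cite{BN}. This suggests that class number series are, up to cusp forms, coupled Eisenstein series of higher depth, which would be a Siegel--Weil formula for the adjoint representation.

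\appendix
\section{}\label{app}
Here we prove Lemma \ref{lem:trunc}. Write $P_\alpha$ for the standard maximal parabolic subgroup attached to a simple root $\alpha$, and put $H_\alpha=H_{P_\alpha}$. Up to positive factors, the $H_\alpha$ form the basis of $\fa_0$ dual to the simple roots. Distinct simple roots have non-positive inner products, so the inverse of their Gram matrix has non-negative entries.

Fix $T_0\in\fa_0$ with $\alpha(T_0)>0$ for all simple $\alpha$. For $P$ conjugate to $P_\alpha$ put $\kappa_P=\kappa_\alpha=\ip{H_\alpha}{T_0}>0$. The linear form $\tr(\ad H|_{\fn_\alpha})$ on $\fa_0$ equals $n_\alpha\ip{H_\alpha}H$ for some $n_\alpha>0$. Hence for $\omega\in N_0M_0(\IR)$ we have
\begin{equation}\label{eq:ell}
\ell_{P_\alpha}(\omega e^Hz_0)=\ip{H_\alpha}H+\mathrm{const}.
\end{equation}
Let $w_P$ generate the top exterior power of $\Lambda\cap\fn$. It determines $P$. The ratio $|w_P|_z/V_P(z)$ depends only on the $\Gamma$-class of $P$, so for $P$ conjugate to $P_\alpha$,
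\begin{equation}\label{eq:w}
n_\alpha\,\ell_P(z)=-\log|w_P|_z+O(1).
\end{equation}

(a) By \eqref{eq:ell}, $H$ is bounded on the intersection of $D_T$ with a Siegel set. Local finiteness follows from \eqref{eq:w}, since the $w_P$ lie in a lattice.

(b) Apply reduction theory to $M_P$, and use the compactness of $(\Gamma\cap N)\bs N(\IR)$. After one of finitely many conjugations we may assume that $P=P_\alpha$ and $z=\omega e^Hz_0$, with $\omega$ bounded and $\beta(H)\geq-C$ for all simple $\beta\neq\alpha$. By \eqref{eq:ell}, $\ip{H_\beta}{H-TT_0}$ is bounded above for all $\beta$, and it is bounded for $\beta=\alpha$. Now
\[
\alpha=\sum_\beta\frac{\ip\alpha\beta}{\beta(H_\beta)}\,\ip{H_\beta}{\cdot\,},
\]
and the coefficients with $\beta\neq\alpha$ are non-positive. So $\alpha(H)\geq T\alpha(T_0)-O(1)$, and $z$ lies in a fixed Siegel set. The upper bounds on $\ip{H_\beta}H$ then give $|H|\ll T$.

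(c) We may take $P=P_\alpha$ and $z_T=ge^{sH_\alpha}z_0$, with $g\in P(\IR)$ fixed and $s=T\kappa_\alpha+O(1)$. As $e^{-sH_\alpha}ge^{sH_\alpha}$ stays bounded, $|w_{P'}|_{z_T}\asymp|e^{-sH_\alpha}w_{P'}|$. Let $P'$ be conjugate to $P_\beta$, and let $\mu$ be the least eigenvalue of $H_\alpha$ that occurs in $w_{P'}$. The eigenspaces are rational and $w_{P'}$ is a lattice vector. So \eqref{eq:w} gives
\[
\ell_{P'}(z_T)\leq s\mu/n_\beta+O(1)
\]
uniformly in $P'$. Only finitely many values of $\mu$ are possible, so it suffices to show that $\kappa_\alpha\mu<n_\beta\kappa_\beta$.

Suppose first that $\beta=\alpha$. The largest eigenvalue of $H_\alpha$ on $\bigwedge^{\dim\fn}\fg$ is $n_\alpha$, and its eigenspace is the line of $w_P$. Since $P'\neq P$, we get $\mu<n_\alpha$.

Suppose now that $\beta\neq\alpha$. The vector $w_{P'}$ lies in the representation generated by $w_{P_\beta}$, whose highest weight is $n_\beta\ip{H_\beta}{\cdot\,}$. So $\mu\leq n_\beta\ip{H_\beta}{H_\alpha}$. The vector $T_0-\kappa_\alpha H_\alpha$ lies in the span of the simple roots other than $\alpha$, and each of them is positive on it. It is therefore a combination of these roots with strictly positive coefficients. Pairing with $H_\beta$ gives $\kappa_\beta>\kappa_\alpha\ip{H_\beta}{H_\alpha}$, which completes the proof. \qed

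\end{document}
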